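\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Sing}{\mathfrak{S}}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\supp}{supp}

\title[Prime tuples with restricted coefficients]{Prime tuples over a finite field with coefficients in arbitrary small sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the Hardy--Littlewood prime $k$-tuple asymptotic for polynomials over a fixed odd finite field $\F_q$ whose coefficients lie in an arbitrary set of at least $C(k)\sqrt q$ elements. Subfields show that the exponent $1/2$ is best possible. If a short block of coefficients is left free, then all the others may be confined to arbitrary sets whose size is a constant independent of $q$.
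\end{abstract}

\maketitle

\section{Introduction}

Following Maynard's work~\cite{May} on primes with missing digits, Porritt~\cite{Por} counted the irreducible polynomials of large degree over $\F_q$ whose coefficients avoid a given set of fewer than $\sqrt q/2$ values. Two questions are left open by such a result. How few values can be allowed? And do the remaining polynomials contain twin primes and the other expected patterns? Here we show that it is enough to \emph{allow} about $\sqrt q$ values, chosen in any way, and that all prime tuples then occur with the predicted frequency.

Given distinct $h_1,\ldots,h_k\in\F_q[t]$ and a monic irreducible $P$, let $\nu(P)$ be the number of classes modulo $P$ occupied by the $h_i$, and put $|P|=q^{\deg P}$. The Hardy--Littlewood constant is
\[\Sing_0=\prod_P\left(1-\frac{\nu(P)}{|P|}\right)\left(1-\frac1{|P|}\right)^{-k},\]
and $\Sing_0\gg_k1$ as soon as $q\geq 2k$.

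\begin{theorem}\label{thm1}
For each $k\geq1$ there are constants $C,c>0$ with the following property. Let $q$ be odd, let $A\subset\F_q$ satisfy $|A|\geq C\sqrt q$, let $n$ be large in terms of $k$, and let $h_1,\ldots,h_k\in\F_q[t]$ be distinct and of degree less than $n$. The number of monic $f$ of degree $n$, with all non-leading coefficients in $A$, for which $f+h_1,\ldots,f+h_k$ are all irreducible is
\[\frac{|A|^n}{n^k}\Big(\Sing+O_k\big(\exp(-cn)\big)\Big).\]
The singular series $\Sing$, defined in \eqref{sing}, lies between $\Sing_0/2$ and $2\Sing_0$. If $A$ is not contained in a coset of a proper additive subgroup of $\F_q$, then for some $c'>0$ depending on $k$ and $q$,
\begin{equation}\label{eval}
\Sing=\Sing_0\left(\frac{1-\nu_A/|A|}{1-\nu(t)/q}+O_{k,q}\big(\exp(-c'\sqrt n)\big)\right),
\end{equation}
where $\nu_A=|A\cap\{-h_1(0),\ldots,-h_k(0)\}|$.
\end{theorem}

\begin{remark}
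The size condition is optimal apart from the value of $C$, even for $k=1$. If $q$ is a square and $A=\F_{\sqrt q}$, then no polynomial of positive even degree with coefficients in $A$ is irreducible over $\F_q$. Our $C$ is large and we have not computed it. In particular we say nothing about the small fields reached in~\cite{Por}, nor about even $q$.
\end{remark}

\begin{example}
For every large prime $p$ and every large $n$, there are twin irreducibles $f,f+1\in\F_p[t]$ of degree $n$ all of whose coefficients are positive integers of size $O(\sqrt p)$. The thresholds for $p$ and $n$, and the implied constant, are absolute.
\end{example}

The sets may vary with the position, and most of them can be much smaller than $\sqrt q$ if a few are correspondingly larger.

\begin{theorem}\label{thm2}
For each $k\geq1$ and $0<\varepsilon\leq1$ there is a constant $C$ with the following property. Let $q$ be odd and $1\leq s\leq\sqrt q$. Let $A_0,\ldots,A_{n-1}\subset\F_q$ satisfy $|A_j|\geq s$ for all $j$, and $|A_j|\geq Cq/s$ for all $j$ in some block of at least $\varepsilon n$ consecutive indices. Then the conclusions of Theorem~\ref{thm1} hold for the polynomials $f=t^n+\sum_{j<n}f_jt^j$ with $f_j\in A_j$, with $|A|^n$ replaced by $\prod_j|A_j|$ and all constants allowed to depend on $\varepsilon$. Formula \eqref{eval} holds with $A=A_0$, provided that no set in the block lies in a coset of a proper additive subgroup.
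\end{theorem}

\begin{example}
Take $s=C$ and $\varepsilon=1/100$. Over every large odd field there are prime $k$-tuples $f+h_1,\ldots,f+h_k$ of every large degree in which the top $99\%$ of the non-leading coefficients of $f$ come from any prescribed set of at least $C$ elements. This $C$ does not grow with $q$.
\end{example}

Porritt's circle method argument has been extended by Moses~\cite{Mos} to constraints that vary with the position, and by Ar\'evalo and Lal\'in~\cite{AL} to other polynomial bases. Special coefficient sets, namely squares, subgroups and intervals, are studied in~\cite{BSS,OS,FSX}. For prime tuples with no restriction on the coefficients, the limit $q\to\infty$ with $n$ fixed was treated by Bary-Soroker~\cite{BS}. Over a fixed field of odd characteristic $p$, the asymptotic for pairs is due to Sawin and Shusterman~\cite{SS} when $q>685090p^2$, and to Gou, Wang and Xu~\cite{GWX} when $q>10^{200}$.

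We do not use the circle method. Cauchy--Schwarz reduces the problem to a family of complete sums whose parameters run over a very sparse Cartesian product. We first bound the mean square of these sums over \emph{all} parameters in large extensions of $\F_q$. This requires correlations of $4k$ arithmetic functions, which we estimate in Lemma~\ref{van} and Corollary~\ref{corr}. We then show that such a bound remains true, in mean, on every Cartesian product with sides at least $\sqrt q$, at a cost only exponential in the dimension. This rests on a Schwartz--Zippel inequality for perverse sheaves, Lemma~\ref{grid}.

Several ingredients have precedents. The idea of reading off weights from moments over extension fields comes from Xu~\cite{Xu}; see also Fouvry, Kowalski, Michel and Sawin~\cite{FKMS}. Stratifications of bounded degree in a fixed dimension are supplied by~\cite{QST}, and Lemma~\ref{grid} is a substitute for them in growing dimension. Locating the top cohomology on a boundary by Artin's theorem is a standard device, used for related sums in~\cite{Saw}. Obtaining exponential Betti number bounds from auxiliary equations of low degree is as in~\cite{GWX}, and Lemma~\ref{four} is modelled on Lemmas 3 and 4 of~\cite{Por}.

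\section{Definitions and set up}

Theorem~\ref{thm1} is the case $\varepsilon=1$, $s=\sqrt q$ of Theorem~\ref{thm2}, so we adopt the hypotheses of the latter throughout. They imply $s\geq C$ and $q\geq C^2$. We take $C$ and $n$ large in terms of $k$ and $\varepsilon$. Implied constants depend only on $k$ and $\varepsilon$ unless we say otherwise.

Let $p$ be the characteristic, let $\mathcal A$ be the set of monic $f$ of degree $n$ with $f_j\in A_j$ for $j<n$, and write $\E$ for an average. Remove the index $0$ from the block, if it is there, and call what is left $L$. Then
\begin{equation}\label{block}
|L|\geq\varepsilon n-1,\qquad |A_j|\geq Cq/s\geq C\sqrt q\quad(j\in L).
\end{equation}
Fix a non-trivial additive character $\psi$ of $\F_q$, extended to larger fields by the trace. For $\theta=\sum\theta_jt^j\in\F_q((1/t))$ put $\mathbf e(\theta)=\psi(\theta_{-1})$. Divisors of polynomials are monic, and $P$ is always irreducible.

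The function
\[\omega_P(f)=\frac{\mathbf 1_{P\nmid(f+h_1)\cdots(f+h_k)}}{1-\nu(P)/|P|}\]
has mean one modulo $P$. The natural prediction for the singular series is $\Sing_0$ times the mean of $\prod_P\omega_P$ over $\mathcal A$. We expand the product and truncate, defining
\begin{equation}\label{sing}
\Sing=\Sing_0\sum_{g\in\mathcal G}\E_{f\in\mathcal A}\,\omega_t(f)\prod_{P\mid g}\big(\omega_P(f)-1\big),
\end{equation}
where $\mathcal G$ is the set of squarefree monic $g$ with $t\nmid g$ and $\deg g\leq\varepsilon n/5$.

For a monic polynomial $F$ of degree $n$ over any finite field, let
\[\mu_e(F)=\sum_{d\mid F,\ \deg d=e}\mu(d),\qquad\text{so that}\qquad\sum_{e\geq0}\mu_e(F)x^e=\prod_{P\mid F}(1-x^{\deg P}).\]
Then $|\mu_e(F)|\leq2^n$, and the von Mangoldt function is $\Lambda(F)=-\sum_{e=1}^ne\mu_e(F)$. For $\underline e=(e_1,\ldots,e_k)$ put $G_{\underline e}(f)=\prod_i\mu_{e_i}(f+h_i)$. Our task is to evaluate
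\begin{equation}\label{dec}
\E_{f\in\mathcal A}\prod_{i=1}^k\Lambda(f+h_i)=(-1)^k\sum_{1\leq e_1,\ldots,e_k\leq n}e_1\cdots e_k\,\E_{f\in\mathcal A}G_{\underline e}(f).
\end{equation}
The main term will come from $\max e_i\leq\delta n$, where $\delta=\varepsilon/(5k)$.

Sheaves are constructible $\Ql$-sheaves, with $\ell\neq p$ and $\Ql$ identified with $\mathbb C$. We write $\mathcal L_\psi$ for the Artin--Schreier sheaf and $\mathcal L_\chi$ for the quadratic Kummer sheaf. Besides the trace formula and the base change theorems, we use the following results.

\begin{enumerate}
\item[(A)] (Artin~\cite[XIV, 3.1]{SGA}.) If $\pi:X\to X'$ is an affine morphism of varieties and $\mathcal F$ is a sheaf, then $\dim\supp R^a\pi_*\mathcal F\leq\dim X-a$.
\item[(B)] (\cite[3.3.1]{Del} and \cite[\S5.1, \S5.3]{BBD}.) If a sheaf has weights at most $0$, then its $H^j_c$ has weights at most $j$. A simple mixed perverse sheaf $\mathcal P$ is pure. If its weight is $w$, then the stalks of $\mathcal H^j(\mathcal P)$ have weights at most $w+j$.
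\item[(C)] (Laumon~\cite[\S1.2, \S1.3]{Lau}.) The Fourier transform $\FT_I$ in a subset $I$ of the coordinates of $\A^M$ is exact for the perverse $t$-structure. It commutes with base change in the other coordinates.
\item[(D)] (Katz~\cite[Theorem 12]{Katz}.) There is an absolute constant $B_0$ such that, if $Z\subset\A^N$ is defined by $N'$ equations of degree at most $2$ and $\xi$ is a polynomial of degree at most $1$, then $\sum_j\dim H^j_c(Z_{\overline\F_q},\mathcal L_\psi(\xi))\leq B_0^{N+N'}$.
\end{enumerate}

\section{Lemmas}

We begin with a vanishing theorem over $\overline\F_q$. Let $m$ be monic of degree $n-e$, and let $\Delta_1,\ldots,\Delta_{K-1}$ be non-zero polynomials of degree less than $n$. Identify $\A^e$ with the space of monic polynomials $d$ of degree $e$, and put
\[F_0(d)=d,\qquad F_i(d)=md+\Delta_i\quad(1\leq i<K).\]
Let $\mathcal R_i$ be the direct image on $\A^e$ of the constant sheaf on the finite cover $\{(d,t):F_i(d)(t)=0\}$. Its stalk at $d$ has the distinct roots of $F_i(d)$ as a basis. So, over a field of definition, $\bigwedge^j\mathcal R_i$ has weight $0$ and trace function $(-1)^j\mu_j(F_i(d))$. For arbitrary $e_1,\ldots,e_{K-1}\geq0$ set
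\[\mathcal K=\textstyle\bigwedge^e\mathcal R_0\otimes\bigotimes_{i=1}^{K-1}\bigwedge^{e_i}\mathcal R_i.\]

\begin{lemma}\label{van}
Suppose that $\lambda\geq10$, that $e\geq20K\lambda$, and that the multiple roots of $m$ have total multiplicity at most $\lambda$. Then $H^j_c(\A^e,\mathcal K)=0$ for $j>2e-\lambda/2+1$.
\end{lemma}

\begin{proof}
We let $d$ tend to infinity in directions which have many double roots. Each double root will produce a non-trivial Kummer sheaf in a separate variable on the boundary.

\emph{Step 1: reduction to the boundary.} Choose a set $\Sigma\subset\overline\F_q$ of $R=\lfloor e/4\rfloor$ points, none of them a root of $m\Delta_1\cdots\Delta_{K-1}$. Put $Q=\prod_{\sigma\in\Sigma}(t-\sigma)^2$ and $N=e-2R\geq10K\lambda$. Let $E_\sigma$ be the polynomial of degree less than $2R$ which is $1$ modulo $(t-\sigma)^2$ and $0$ modulo $Q/(t-\sigma)^2$. Each $d\in\A^e$ is uniquely of the form
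\[d=d_y+Qg,\qquad d_y=d_*+\sum_{\sigma\in\Sigma}y_\sigma E_\sigma,\qquad\deg g<N,\]
where $d_*-t^NQ$ has degree less than $2R$ and vanishes on $\Sigma$. The possible $d_*$ form an affine space of dimension $R$. By the Leray spectral sequence, it suffices to fix $d_*$ and prove
\begin{equation}\label{fib}
H^j_c(\A^R\times\A^N,\mathcal K)=0\qquad\text{for }j>2(R+N)-\lambda/2+1.
\end{equation}

Let $X=\A^R\times\PP^N$, with coordinates $(y,[g:z])$, so that now $d=d_y+Qg/z$. Let $\iota$ be the inclusion of $\{z\neq0\}=\A^R\times\A^N$, let $\partial$ be the complement, and let $\pi:\A^R\times\A^N\to\A^R$ be the projection. By (A), $H^b_c(\A^R,R^a\pi_*\mathcal K)$ vanishes unless $b\leq R+(R+N-a)$. Since $X$ is proper over $\A^R$,
\[H^j_c(X,R\iota_*\mathcal K)=H^j_c(\A^R,R\pi_*\mathcal K)=0\qquad\text{for }j>2R+N.\]
In this range $H^{j-1}_c(\partial,R\iota_*\mathcal K)$ therefore surjects onto the group in \eqref{fib}. Writing $\mathcal B^a=(R^a\iota_*\mathcal K)|_\partial$, it remains to stratify $\partial$ so that each stratum $Z$ satisfies
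\begin{equation}\label{str}
H^b_c(Z,\mathcal B^a)=0\qquad\text{for }a+b>2(R+N)-\lambda/2.
\end{equation}
Let $Z_a$ be the set of points of $Z$ at which $\mathcal B^a$ has non-zero stalk, which we may assume non-empty. Since $\iota$ is affine, (A) gives
\begin{equation}\label{dimz}
2\dim Z_a+a\leq R+N+\dim Z.
\end{equation}

\emph{Step 2: the strata.} For $\sigma\in\Sigma$ let $c_{i,\sigma}=F_i(d)(\sigma)$. Explicitly,
\[c_{0,\sigma}=y_\sigma,\qquad c_{i,\sigma}=m(\sigma)y_\sigma+\Delta_i(\sigma)\quad(i\geq1).\]
Let $\kappa(g)$ be $N$ minus the number of simple roots of $g$ in $\A^1$ that are not roots of $mQ$. Our first stratum is the closed set on which either $\kappa(g)>\lambda$, or $\prod_ic_{i,\sigma}$ vanishes for more than $\lambda$ values of $\sigma$. A polynomial $g$ has at most $N-\kappa(g)/2$ distinct roots other than those of $mQ$. So this stratum has dimension at most $R+N-\lambda/2$, and \eqref{str} follows from \eqref{dimz}.

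We stratify the rest of $\partial$ according to the set
\[T=\Big\{\sigma\in\Sigma:\ g(\sigma)\prod_ic_{i,\sigma}\neq0\Big\},\qquad|T|\geq R-2\lambda\geq\lambda.\]
Each of these strata is a product $Z=Y\times Z'$. Here $Y=\prod_{\sigma\in T}Y_\sigma$, where $Y_\sigma$ is the $y_\sigma$-line with the zeros of the $c_{i,\sigma}$ removed, and $Z'$ carries the remaining coordinates. We claim that on each fibre $Y$ the sheaf $\mathcal B^a$ is a direct sum, possibly empty, of sheaves of the form
\begin{equation}\label{kum}
\mathcal L=\bigotimes_{\sigma\in T}\mathcal L_\chi\Big(y_\sigma\prod_{i\in I_\sigma}c_{i,\sigma}\Big),\qquad I_\sigma\subset\{1,\ldots,K-1\}.
\end{equation}
As $\Delta_i(\sigma)\neq0$, the factor indexed by $\sigma$ is ramified at $y_\sigma=0$, so its compactly supported cohomology on $Y_\sigma$ lies in degree $1$. Given the claim, $H^*_c(Y,\mathcal B^a)$ thus lies in degree $|T|$, and $Z_a$ is a union of fibres. Hence $H^b_c(Z,\mathcal B^a)=0$ for $b>2\dim Z_a-|T|$, and \eqref{str} again follows from \eqref{dimz}.

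\emph{Step 3: splitting the roots near $Y$.} Fix a fibre, lying over $[g_0:0]$. By smooth base change we may replace $X$ by the affine cone with coordinates $(y,g,z)$, and regard $Y$ as lying over $(g_0,0)$. Invert the $c_{i,\sigma}$ with $\sigma\in T$, and a coefficient of $g$ which is non-zero at $g_0$. Let $X^h$ be the henselisation of the resulting affine variety along its closed subvariety $Y$.

Put $m_0=1$, $\Delta_0=0$, and $m_i=m$ for $i\geq1$. We view polynomials of degree at most $l$ as sections of $\mathcal O(l)$ on $\PP^1$. The section
\[\widetilde F_i=zF_i(d)=m_i(zd_y+Qg)+z\Delta_i\]
of $\mathcal O(e+\deg m_i)$ defines a divisor in $X^h\times\PP^1$, finite and flat over $X^h$. Where $z\neq0$ this is the cover defining $\mathcal R_i$. Over $Y$ it is the constant divisor of $m_iQg_0$, so it splits over $X^h$ into disjoint pieces indexed by the zeros of $m_iQg_0$.

Let $S$ be the set of multiple zeros of $mQg_0\in H^0(\mathcal O(n))$ in $\PP^1\setminus T$, and let $W_i$ be the union of the pieces indexed by $S$. The total order of vanishing on $S$ is at most $\lambda+\kappa(g_0)$ for $m$, at most $4\lambda$ for $Q$, and at most $\kappa(g_0)$ for $g_0\in H^0(\mathcal O(N))$. Consequently
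\begin{equation}\label{small}
\sum_i\deg W_i\leq7K\lambda\leq N.
\end{equation}
Each $\sigma\in T$ gives a piece of degree two. All other pieces have degree one and contribute constant summands to $\mathcal R_i$.

For $\sigma\in T$, the corresponding piece comes from a factorisation
\[\widetilde F_i=\big((t-\sigma)^2+w_1(t-\sigma)+w_0\big)\Phi(t),\]
in which $\Phi(\sigma)$ is a unit, constant on $Y$. Since $(t-\sigma)^2$ divides $\widetilde F_i$ modulo $z$, we have $w_1=zw_1'$ for some $w_1'$. Setting $t=\sigma$ gives $w_0=zc_{i,\sigma}/\Phi(\sigma)$. The discriminant of the quadratic factor is therefore
\[zc_{i,\sigma}\left(-\frac4{\Phi(\sigma)}+\frac{z(w_1')^2}{c_{i,\sigma}}\right).\]
The bracket is a non-zero constant on $Y$. As $p$ is odd, it is the square of a unit on $X^h$. So this piece contributes $\Ql\oplus\mathcal L_\chi(zc_{i,\sigma})$ to $\mathcal R_i$.

\emph{Step 4: the pieces $W_i$.} We show that $z$ and the $W_i$ factor through a smooth map which is constant on $Y$. Let $\mathcal M$ be the scheme of tuples $(z,(y_\sigma)_{\sigma\notin T},(W_i),\gamma)$ of the following kind. The $W_i$ are effective divisors on $\PP^1\setminus T$ of the degrees found above, $\gamma$ is a section of $\mathcal O(N-1)$ on $W=\sum_iW_i$, and for each $i$
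\[m_i\Big(zd_*+z\sum_{\sigma\notin T}y_\sigma E_\sigma+Q\gamma\Big)+z\Delta_i\quad\text{vanishes on }W_i.\]
Let $X'$ be the scheme of tuples $(y,g,z,(W_i))$, with divisors of the same kind, such that $\widetilde F_i$ vanishes on $W_i$ for each $i$. The only pole of $E_\sigma/Q$ is at $\sigma$, so
\[\gamma=\Big(g+z\sum_{\sigma\in T}y_\sigma E_\sigma/Q\Big)\Big|_W\]
defines a map $X'\to\mathcal M$. By \eqref{small}, restriction $H^0(\PP^1,\mathcal O(N-1))\to H^0(W,\mathcal O(N-1))$ is onto. So before the vanishing conditions are imposed, our map is a surjection of vector bundles. The conditions defining $X'$ are the pullbacks of those defining $\mathcal M$, and hence $X'\to\mathcal M$ is smooth.

By Hensel's lemma, $X'$ is \'etale over the $(y,g,z)$-space wherever each $W_i$ is disjoint from the remaining zeros of $\widetilde F_i$. The divisors of Step 3 thus give a pro-\'etale map $X^h\to X'$. The composite $\beta:X^h\to\mathcal M$ is a limit of smooth maps. It is constant on $Y$, where $z=0$ and $\gamma=g_0|_W$.

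Now expand the exterior powers in $\mathcal K$ using the decompositions of Step 3. The summands of $\mathcal R_0$ have stalks of dimension at most the degrees of the pieces, and these degrees add up to $e$. So $\bigwedge^e\mathcal R_0$ is the tensor product of their top exterior powers, and contains the factor $\mathcal L_\chi(zy_\sigma)$ for every $\sigma\in T$. It follows that on $X^h[1/z]$ the sheaf $\mathcal K$ is a direct sum of sheaves $\beta^*\mathcal F\otimes\mathcal L$, with $\mathcal F$ a sheaf on $\mathcal M[1/z]$ and $\mathcal L$ as in \eqref{kum}. Since $\mathcal L$ is lisse on all of $X^h$, smooth base change gives
\[R^a\iota_*(\beta^*\mathcal F\otimes\mathcal L)=\beta^*(R^a\iota_*\mathcal F)\otimes\mathcal L,\]
where $\iota$ denotes the inclusion of $\{z\neq0\}$ in either scheme. The first factor on the right is constant on $Y$. This proves the claim.
\end{proof}

\begin{corollary}\label{corr}
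Let $\F$ be a finite extension of $\F_q$, and let $b_1,\ldots,b_K\in\F[t]$ have degree less than $n$, with $b_i\neq b_1$ for $i\geq2$. Suppose that $0\leq e_i\leq n$, $\lambda\geq10$ and $e_1\geq20K\lambda$. Then, averaging over all monic $f\in\F[t]$ of degree $n$,
\[\E_f\prod_{i=1}^K\mu_{e_i}(f+b_i)\ll_{n,K,p}|\F|^{-\lambda/5}.\]
\end{corollary}

\begin{proof}
Open the first factor by writing $f+b_1=md$ with $\deg d=e_1$. The sum over $f$ becomes
\[\sum_m\sum_d\mu(d)\prod_{i\geq2}\mu_{e_i}(md+b_i-b_1).\]
The $m$ whose multiple roots have total multiplicity greater than $\lambda$ form a proportion $O_n(|\F|^{-\lambda/2})$, and we bound their contribution trivially. For the others, Lemma~\ref{van} and (B) bound the inner sum by $|\F|^{e_1-\lambda/4+1/2}$ times the total Betti number of $\mathcal K$. That number is $O_{n,K,p}(1)$, by constructibility in the family of all $(m,(\Delta_i))$.
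\end{proof}

The implied constant here is uncontrolled in $n$, but only the exponent will matter. For a complex $\mathcal C$ on $\A^M$ and $I\subset\{1,\ldots,M\}$, let $\rho_I(\mathcal C)$ be the total dimension of the stalk cohomology of $\FT_I\mathcal C$ at a geometric generic point. By (C), $\rho_I$ is additive in exact sequences of perverse sheaves, and $\rho_I(\mathcal C)=\sum_j\rho_I({}^p\mathcal H^j\mathcal C)$.

\begin{lemma}\label{grid}
Let $\mathcal P$ be a perverse sheaf on $\A^M$ over $\overline\F_q$, and let $S_1,\ldots,S_M\subset\overline\F_q$ be finite. For every integer $i$,
\[\sum_{u\in S_1\times\cdots\times S_M}\dim\mathcal H^{i-M}(\mathcal P)_u\leq\sum_{|I|=i}\rho_I(\mathcal P)\prod_{l\notin I}|S_l|.\]
\end{lemma}

\begin{proof}
We use induction on $M$, the case $M=0$ being trivial. The restriction of $\mathcal P$ to a hyperplane $u_M=x$ has only two perverse cohomology sheaves, $\mathcal P_x^{-1}$ and $\mathcal P^0_x$ (see~\cite[4.1.10]{BBD}). So for $u=(u',x)$,
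\[\dim\mathcal H^{i-M}(\mathcal P)_u\leq\dim\mathcal H^{i-(M-1)}(\mathcal P^{-1}_x)_{u'}+\dim\mathcal H^{(i-1)-(M-1)}(\mathcal P^0_x)_{u'}.\]
By the induction hypothesis, it is enough to show for $I\subset\{1,\ldots,M-1\}$ that
\begin{equation}\label{two}
\rho_I(\mathcal P_x^{-1})\leq\rho_I(\mathcal P),\qquad\sum_{x\in S_M}\rho_I(\mathcal P^0_x)\leq\rho_{I\cup\{M\}}(\mathcal P).
\end{equation}

Let $\mathcal Q$ be the restriction of $(\FT_I\mathcal P)[1-M]$ to the line over a geometric generic point of $\A^{M-1}$. It is perverse of generic rank $\rho_I(\mathcal P)$, and its Fourier transform has generic rank $\rho_{I\cup\{M\}}(\mathcal P)$. By (C) we also have $\rho_I(\mathcal P^j_x)=\dim\mathcal H^j(\mathcal Q)_x$ for $j=-1,0$.

The sheaf $\mathcal H^{-1}(\mathcal Q)$ has no sections with finite support, so none of its stalks is larger than the generic one. This is the first inequality in \eqref{two}. The punctual sheaf $\mathcal H^0(\mathcal Q)$ is a perverse quotient of $\mathcal Q$, and its Fourier transform has rank $\sum_x\dim\mathcal H^0(\mathcal Q)_x$. The second inequality now follows from exactness of the Fourier transform.
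\end{proof}

\begin{corollary}\label{transfer}
Let $\mathcal C$ be a mixed complex on $\A^M$ over $\F_q$ with trace function $\Theta$. Let $r\geq0$ be an integer and $\rho\geq1$. Suppose that $\rho_I(\mathcal C)\leq\rho$ for all $I$, that $|\Theta|\leq\rho q^r$ on $\F_q^M$, and that
\begin{equation}\label{ms}
\sup_{\F}\ |\F|^{-r}\,\E_{u\in\F^M}|\Theta(u)|^2<\infty,
\end{equation}
where $\F$ runs over the finite extensions of $\F_q$. If $S_1,\ldots,S_M\subset\F_q$ each have at least $s$ elements, where $1\leq s\leq\sqrt q$, then
\[\E_{u\in S_1\times\cdots\times S_M}|\Theta(u)|\leq2^M\rho^2(q/s)^r.\]
\end{corollary}

\begin{proof}
Decompose the ${}^p\mathcal H^j\mathcal C$ into simple constituents over $\F_q$ and collect terms. This gives $\Theta=\sum_{\mathcal P}n_{\mathcal P}t_{\mathcal P}$ over every $\F$, where the $\mathcal P$ are pairwise non-isomorphic simple perverse sheaves with trace functions $t_{\mathcal P}$, the $n_{\mathcal P}$ are non-zero integers, and $\sum|n_{\mathcal P}|\rho_I(\mathcal P)\leq\rho$.

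We first show that the largest weight $w$ of any $\mathcal P$ is at most $M+r$. If $\mathcal P$ has weight $w'$, then (B) and the support conditions for a simple perverse sheaf give $\sum_{u\in\F^M}|t_{\mathcal P}(u)|^2\ll_{\mathcal P}|\F|^{w'}$. They also show that any fixed proper closed subset of its support contributes $O(|\F|^{w'-1})$. For $\mathcal P,\mathcal P'$ of weight $w$, consider
\[q^{-jw}\sum_{u\in\F_{q^j}^M}t_{\mathcal P}(u)\overline{t_{\mathcal P'}(u)}\qquad(j\geq1).\]
This tends to zero if the supports differ. Otherwise we may restrict to a smooth dense open subset of the support on which both are shifts of irreducible lisse sheaves. The trace formula and (B) then identify the expression, up to $o(1)$, with the trace of the $j$th power of Frobenius on the space of geometric homomorphisms $\mathcal P'\to\mathcal P$. This action is semisimple with eigenvalues of modulus one. By Schur's lemma, the Ces\`aro mean in $j$ is $1$ if $\mathcal P=\mathcal P'$ and $0$ otherwise. Hence $\limsup_jq^{-jw}\sum_u|\Theta(u)|^2\geq1$, and \eqref{ms} forces $w\leq M+r$.

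Put $b_i(u)=\sum|n_{\mathcal P}|\dim\mathcal H^{i-M}(\mathcal P)_u$ for $0\leq i\leq M$. By (B), $|\Theta(u)|\leq\sum_ib_i(u)q^{(r+i)/2}$ on $\F_q^M$. If $b_i(u)\neq0$ for some $i>r$, we use $|\Theta(u)|\leq\rho q^r$ instead. In either case
\[|\Theta(u)|\leq\rho\sum_ib_i(u)q^{(r+\min(i,r))/2}.\]
By Lemma~\ref{grid}, the mean of $b_i$ over $S_1\times\cdots\times S_M$ is at most $\binom Mi\rho s^{-i}$. As $1\leq s\leq\sqrt q$, the quantity $s^{-i}q^{(r+\min(i,r))/2}$ is largest at $i=r$, where it equals $(q/s)^r$.
\end{proof}

We can now dispose of every term of \eqref{dec} which involves a long divisor.

\begin{lemma}\label{long}
If $1\leq e_1,\ldots,e_k\leq n$ and $\max e_i>\delta n$, then $|\E_{f\in\mathcal A}G_{\underline e}(f)|\leq2^{-n}$.
\end{lemma}

\begin{proof}
We may suppose $e_1>\delta n$. Write $G=G_{\underline e}$, and put $\lambda=\delta n/(80k)$ and $r=\lfloor\lambda/10\rfloor$. Choose $J\subset L$ with $|J|=r$. Let $V$ be the span of the $t^j$ with $j\in J$, let $U_0$ be the span of the other $t^j$ with $j<n$, and let $U=t^n+U_0$. For a finite extension $\F$ of $\F_q$, with $G$ computed in $\F[t]$, define
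\[\Theta(u,u')=\sum_{v\in V(\F)}G(u+v)G(u'+v),\qquad u,u'\in U(\F).\]
We have $\mathcal A=\mathcal A_U+\mathcal A_V$ for Cartesian products $\mathcal A_U\subset U(\F_q)$ and $\mathcal A_V\subset V(\F_q)$. Apply Cauchy--Schwarz in $v$ and extend the sum to all of $V(\F_q)$. By \eqref{block},
\begin{equation}\label{cs}
|\E_{f\in\mathcal A}G(f)|^2\leq\Big(\frac s{Cq}\Big)^r\,\E_{u,u'\in\mathcal A_U}\Theta(u,u').
\end{equation}
We check the hypotheses of Corollary~\ref{transfer} on $U\times U$, which has dimension $M=2(n-r)$.

For the mean square, put $H_{v,v'}(f)=G(f+v)G(f+v')$. Then
\[\E_{u,u'\in U(\F)}|\Theta(u,u')|^2=\sum_{v,v'\in V(\F)}\big|\E_{u\in U(\F)}H_{v,v'}(u)\big|^2.\]
The pairs with $v'-v\in\{h_1-h_i:1\leq i\leq k\}$ contribute $O_{n,k}(|\F|^r)$. Take any other pair and write $H=H_{v,v'}$. The set $U$ is one of the $|\F|^r$ cosets of $U_0$ among the monic $f$ of degree $n$, so
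\[\big|\E_{u\in U}H(u)\big|^2\leq|\F|^r\,\E_f\big|\E_{w\in U_0}H(f+w)\big|^2=|\F|^r\,\E_{w\in U_0}\E_fH(f)H(f+w).\]
The last average over $f$ involves $4k$ shifts. For all but at most $2k$ values of $w$, the shift $h_1+v$ differs from all the others, and Corollary~\ref{corr} applies with $K=4k$. The right side is therefore
\[\ll_{n,k,p}|\F|^r\big(|\F|^{-\lambda/5}+|\F|^{r-n}\big)\ll|\F|^{-r}.\]
Summing over $v,v'$ proves \eqref{ms}.

To construct $\mathcal C$, we write the M\"obius function as a Ramanujan sum. For $d$ monic of degree $e\geq1$,
\[\mu(d)=\sum_{\deg x<e,\ (x,d)=1}\mathbf e(x/d)=\sum_{\deg x<e,\ (x,d)=1}\psi(x_{e-1}).\]
Hence, over every $\F$, the value $\mu_e(F)$ is the sum of $\psi(x_{e-1})$ over the solutions of
\[dm=F,\qquad xx'=1+dx'',\]
with $d,m$ monic of degrees $e,n-e$, with $\deg x,\deg x'<e$, and with $\deg x''<e-1$. These are at most $3n$ equations of degree at most two in at most $4n$ new variables. Doing this for each of the $2k$ factors in $\Theta$, we obtain a variety $\pi:Z\to U\times U$ and a linear form $\xi$ such that $\Theta$ is the trace function of $\mathcal C=R\pi_!\mathcal L_\psi(\xi)$. Up to a shift, the stalk of $\FT_I\mathcal C$ at any closed point is of the shape considered in (D), with $O(kn)$ variables and equations. Also $|\Theta|\leq4^{kn}q^r$ over $\F_q$. So we may take $\rho=B^{kn}$ with $B$ absolute.

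Corollary~\ref{transfer} and \eqref{cs} now give
\[|\E_{f\in\mathcal A}G(f)|^2\leq4^nB^{2kn}C^{-r}.\]
Since $r\gg n$, this is at most $4^{-n}$ when $C$ is large enough.
\end{proof}

The short divisors need only elementary Fourier analysis. Let $\widehat A_l(x)=\E_{a\in A_l}\psi(ax)$, and define
\[\Xi_j=\sum_\theta\prod_{l\in L}\big|\widehat A_l(\theta_{-l-1})\big|,\]
where $\theta=a/g$ runs over the reduced fractions with $g$ monic, $t\nmid g$ and $\deg a<\deg g=j$.

\begin{lemma}\label{four}
Let $1\leq j\leq\varepsilon n/5$.
\begin{enumerate}
\item[(i)] We have $\Xi_j\leq(q/C^2)^j$.
\item[(ii)] If no $A_l$ with $l\in L$ lies in a coset of a proper additive subgroup, then $\Xi_j\leq q^{2j}\eta^{\lfloor|L|/j\rfloor}$ for some $\eta<1$ depending only on $q$.
\item[(iii)] For each $P\neq t$, let $\beta_P$ be a function modulo $P$ of mean zero whose normalised Fourier coefficients have modulus at most $(D/q)^{\deg P}$. Let $\varphi$ be a function modulo $t$. Then
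\[\sum_{g\in\mathcal G,\ \deg g=j}\Big|\E_{f\in\mathcal A}\,\varphi(f)\prod_{P\mid g}\beta_P(f)\Big|\leq\|\varphi\|_\infty(D/q)^j\,\Xi_j.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a non-zero proper fraction whose denominator is prime to $t$ and has degree at most $i$. After multiplication by any power of $t$, its fractional part has absolute value at least $q^{-i}$. So it cannot have $i$ consecutive zero digits.

Applied to differences, this shows that any $2j$ consecutive digits determine the fraction $\theta$ in $\Xi_j$. Since $4j\leq|L|$, we can choose two disjoint runs of $2j$ indices in $L$ and discard the other factors. Cauchy--Schwarz and the identity $\sum_x|\widehat A_l(x)|^2=q/|A_l|\leq\sqrt q/C$ give (i).

In case (ii) we have $|\widehat A_l(x)|\leq\eta<1$ for $x\neq0$. Each $\theta$ has at least $\lfloor|L|/j\rfloor$ non-zero digits in the relevant positions, and there are at most $q^{2j}$ fractions.

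For (iii), the Chinese remainder theorem writes $\prod_{P\mid g}\beta_P(f)$ as a combination of the characters $\mathbf e(af/g)$ with $(a,g)=1$, with coefficients at most $(D/q)^j$. The coefficients of a random $f\in\mathcal A$ are independent and $0\notin L$, so $|\E\,\varphi(f)\mathbf e(\theta f)|\leq\|\varphi\|_\infty\prod_{l\in L}|\widehat A_l(\theta_{-l-1})|$.
\end{proof}

\begin{lemma}\label{short}
We have
\[(-1)^k\sum_{1\leq e_1,\ldots,e_k\leq\delta n}e_1\cdots e_k\,\E_{f\in\mathcal A}G_{\underline e}(f)=\Sing+O(2^{-\delta n/2}).\]
\end{lemma}

\begin{proof}
For variables $x=(x_1,\ldots,x_k)$ put
\[\varphi_P(f)=\prod_i\big(1-x_i^{\deg P}\mathbf 1_{P\mid f+h_i}\big),\qquad\pi_P=\prod_i\big(1-x_i^{\deg P}/|P|\big).\]
As formal power series, $\prod_P\varphi_P(f)=\sum_{\underline e}G_{\underline e}(f)x^{\underline e}$ and $\prod_P\pi_P=\prod_i(1-x_i)$. Write $\varphi_P=\alpha_P+\beta_P$, where $\alpha_P$ is the mean of $\varphi_P$ modulo $P$, and expand the product over $P\neq t$. Every monomial in $\beta_P$ has total degree at least $\deg P$, and $k\delta n=\varepsilon n/5$. So when $\max e_i\leq\delta n$, the mean $\E_{f\in\mathcal A}G_{\underline e}(f)$ is the coefficient $z_{\underline e}$ of $x^{\underline e}$ in $H(x)\prod_i(1-x_i)$, where
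\[H(x)=\sum_{g\in\mathcal G}\Big(\E_{f\in\mathcal A}\,\varphi_t(f)\prod_{P\mid g}\beta_P(f)\Big)\prod_{P\mid tg}\frac1{\pi_P}\prod_{P\nmid tg}\frac{\alpha_P}{\pi_P}.\]

We bound $H$ on the polydisc $|x_i|\leq2$, assuming as we may that $C\geq6^k$, so that $q\geq36^k$. There $|\pi_P|\geq1/2$. The function $\varphi_P-1$ is supported on at most $k$ classes and bounded by $3^{k\deg P}$, so its Fourier coefficients are at most $(6^k/q)^{\deg P}$. In particular $\alpha_P/\pi_P=1+O(|P|^{-1/2})$. If $P$ does not divide $\Delta=\prod_{i<j}(h_i-h_j)$, then $\alpha_P=1-\sum_ix_i^{\deg P}/|P|$, and so $\alpha_P/\pi_P=1+O(|P|^{-3/2})$. As $\deg\Delta\leq k^2n$, splitting at $|P|=n$ gives $\sum_{P\mid\Delta}|P|^{-1/2}\ll\sqrt n$. The last product in $H$ therefore converges uniformly and is at most $\exp(O(\sqrt n))$. By parts (i) and (iii) of Lemma~\ref{four},
\[|H(x)|\leq\exp(O(\sqrt n))\sum_{j\geq0}(2\cdot6^k/C^2)^j\leq\exp(O(\sqrt n)).\]

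Cauchy's estimate gives $|z_{\underline e}|\leq\exp(O(\sqrt n))2^{-e_1-\cdots-e_k}$. Hence the sum $(-1)^k\sum e_1\cdots e_kz_{\underline e}$ may be extended to all $\underline e$ with an error $O(2^{-\delta n/2})$. The complete sum is
\[(-1)^k\frac{\partial^k}{\partial x_1\cdots\partial x_k}\Big(H(x)\prod_i(1-x_i)\Big)\Big|_{x=(1,\ldots,1)}=H(1,\ldots,1).\]
At this point $\alpha_P=1-\nu(P)/|P|$, $\varphi_P=\alpha_P\omega_P$ and $\beta_P=\alpha_P(\omega_P-1)$. Comparison with \eqref{sing} shows that $H(1,\ldots,1)=\Sing$.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}

Inserting Lemmas~\ref{long} and~\ref{short} into \eqref{dec}, we find
\begin{equation}\label{vm}
\E_{f\in\mathcal A}\prod_{i=1}^k\Lambda(f+h_i)=\Sing+O\big(2^{-\delta n/2}+n^{2k}2^{-n}\big).
\end{equation}

Next we remove the $f$ for which some $f+h_i$ equals $P^l$ with $l\geq2$. If $p\mid l$, then $f_j$ is determined for every $j<n$ prime to $p$. This accounts for a proportion $O(2^{-n/2})$ of $\mathcal A$. If $p\nmid l$, then $P$ is determined by $l$ and the top $\lfloor n/2\rfloor$ non-leading coefficients of $P^l$. So once those coefficients of $f$ are chosen, at most $kn$ choices of the others are affected, which is a proportion $O(n2^{-n/2})$. For all remaining $f$, the product in \eqref{vm} is $n^k$ if every $f+h_i$ is irreducible, and $0$ otherwise. The number of prime tuples is thus
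\[\frac{|\mathcal A|}{n^k}\Big(\Sing+O\big(\exp(-cn)\big)\Big).\]

It remains to study $\Sing$. The term $g=1$ of the sum in \eqref{sing} is
\[\tau=\E_{f\in\mathcal A}\,\omega_t(f)=\frac{1-\nu_{A_0}/|A_0|}{1-\nu(t)/q}=1+O(1/C).\]
The Fourier coefficients of $\omega_P-1$ are at most $2k/|P|$, and $|\omega_t|\leq2$. So Lemma~\ref{four} gives
\begin{equation}\label{last}
\Big|\frac{\Sing}{\Sing_0}-\tau\Big|\leq2\sum_{1\leq j\leq\varepsilon n/5}(2k/q)^j\,\Xi_j\leq2\sum_{j\geq1}(2k/C^2)^j.
\end{equation}
Hence $\Sing_0/2\leq\Sing\leq2\Sing_0$ for large $C$.

Finally, suppose that no set in the block lies in a coset of a proper additive subgroup. In the middle sum of \eqref{last}, use Lemma~\ref{four}(ii) for $j\leq c_1\sqrt n$ and Lemma~\ref{four}(i) for larger $j$. If $c_1$ is small in terms of $k$, $\varepsilon$ and $q$, then both ranges contribute $O_{k,\varepsilon,q}(\exp(-c'\sqrt n))$. This is \eqref{eval}, and both theorems follow. \qed

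\begin{remark}
Since $\mu_n(F)=\mu(F)$ when $\deg F=n$, Lemma~\ref{long} also contains Chowla's conjecture on the same sets, in the form $|\E_{f\in\mathcal A}\,\mu(f+h_1)\cdots\mu(f+h_k)|\leq2^{-n}$.
\end{remark}

\end{document}
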